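\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ids}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\dimH}{\dim_{\mathrm{H}}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{\bf On the Smoothness of the Density of States\\ for Potentials with Finitely Many Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model on the integers with a potential that takes $N$ values. For every $\alpha<N$ and almost every sufficiently small choice of the values, the integrated density of states is of class $C^\alpha$ away from the centre and the edges of the band. Smoothness on the whole line is obtained for $\alpha<N-4$, and at any strength of disorder if each value has small enough probability.
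\end{abstract}

\section{Introduction}

Simon and Taylor proved in \cite{ST} that the integrated density of states $\ids$ of the one-dimensional Anderson model is $C^\infty$ if the law of the potential has a compactly supported density with a little regularity. Campanino and Klein obtained smoothness in \cite{CK} from decay of the Fourier transform of the law. Neither result covers a potential with finitely many values. In that case $\ids$ is H\"older continuous by a theorem of Le~Page, see \cite{CKM}, but it may be singular at strong disorder \cite{CKM,MM}. For the Bernoulli potential $\pm\lambda$, an argument of Halperin, made rigorous in \cite{ST}, bounds the H\"older exponent by $2\log 2/\operatorname{arccosh}(1+\lambda)$. This obstruction disappears at weak disorder, and $\ids$ is expected to become smoother and smoother as $\lambda\to0$, see \cite{B2}.

Bourgain showed in \cite{B1} that for the Bernoulli potential the H\"older exponent tends to $1$ as $\lambda\to0$, at energies away from $0$ and $\pm2$. Hart and Vir\'ag gave a quantitative version for general bounded laws in \cite{HV}. In \cite{B2}, Bourgain obtained any given number of derivatives for certain small algebraic numbers $\lambda$. His proof rests on expansion in subgroups of $\mathrm{SL}_2(\R)$ with algebraic entries, so it applies to countably many potentials. A Diophantine assumption is also made in the recent work \cite{AC} on absolute continuity of Furstenberg measures. These papers leave open whether smoothness is typical for potentials with finitely many values, or whether it depends on arithmetic.

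For Bernoulli convolutions, questions of this kind were answered by Solomyak \cite{Sol} and by Peres and Schlag \cite{PS}, who integrated over the parameter and used transversality of power series. A geometric form of transversality was introduced by Tsujii in \cite{T1}, and used by Avila, Gou\"ezel and Tsujii in \cite{AGT} to prove that invariant measures have smooth densities. In \cite{T2}, Tsujii expressed it as a bound on negative moments of the action on covectors. DeWitt and Dolgopyat used such moments for random diffeomorphisms in \cite{DD}.

In this paper we apply that technique with the values of the potential included in the phase space, and we prove that smoothness is typical. Let the potential take the values $v_1,\ldots,v_N$ with fixed probabilities and mean zero, and let $I$ be an open set of energies with closure in $(-2,2)\setminus\{0\}$. We show that for every $\varepsilon>0$ there is a $\delta>0$ such that for all $\alpha>0$,
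\[
  \dimH\{\, v : |v|<\delta,\ \ids_v\notin C^\alpha(I) \,\}\le \alpha-1+\varepsilon .
\]
The vectors $v$ form a space of dimension $N-1$. Hence, given $\alpha<N$, the function $\ids_v$ is $C^\alpha$ on all of $I$ for almost every small $v$. Each additional value gives one more derivative. For $\alpha<N-4$ we get smoothness on the whole line. We also get it without any smallness of $v$, if the probabilities of the values are small enough.

For a fixed $N$ we do not obtain smoothness of every order. In particular, for the Bernoulli potential our result stops below $C^2$, and the full conjecture for that potential is not proved here.

\section{Outline of the Paper}

Section~\ref{sec:background} recalls what we need about random Schr\"odinger operators. The transversality condition is defined in Section~\ref{sec:trans}, and the theorem that derives smoothness from it is stated in Section~\ref{sec:smooth}. Section~\ref{sec:criterion} gives a way of checking the condition. We check it in three situations in Section~\ref{sec:examples}, and this yields the results described above. The theorem of Section~\ref{sec:smooth} is proved in Section~\ref{sec:proof}.

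\section{Random Schr\"odinger Operators}\label{sec:background}

Fix $N\ge2$ and a probability vector $p=(p_1,\ldots,p_N)$ with positive entries. Let $\omega_n$, $n\in\Z$, be independent with $\PP(\omega_n=i)=p_i$. For $v\in\R^N$ define an operator on $\ell^2(\Z)$ by
\[
  (H\psi)_n=\psi_{n+1}+\psi_{n-1}+v_{\omega_n}\psi_n .
\]
Its integrated density of states is $\ids_v(E)=\EE\langle\delta_0,1_{(-\infty,E]}(H)\delta_0\rangle$. Adding a constant to the potential only translates the energy, so we take $v$ in
\[
  V=\Bigl\{\,v\in\R^N:\sum p_iv_i=0\,\Bigr\}.
\]
A function is $C^\alpha$ on an open set if it has $\lfloor\alpha\rfloor$ continuous derivatives and the last one is locally H\"older of order $\alpha-\lfloor\alpha\rfloor$. Vectors are measured in the Euclidean norm. A negative upper bound for the dimension of a set means that the set is empty.

\subsection{Transfer matrices}

Let $\one=(1,\ldots,1)$ and $u=E\one-v$. The map $(E,v)\mapsto u$ is a linear isomorphism from $\R\times V$ to $\R^N$. The transfer matrices are
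\[
  A_i=A_i(u)=\begin{pmatrix}u_i&-1\\1&0\end{pmatrix},\qquad i=1,\ldots,N .
\]
For a word $w=i_1\cdots i_n$ we write $A_w=A_{i_1}\cdots A_{i_n}$ and $p_w=p_{i_1}\cdots p_{i_n}$. A matrix $A\in\mathrm{SL}_2(\R)$ acts on the circle $\T=\R/\pi\Z$ of directions $e_\theta=(\cos\theta,\sin\theta)$, and
\begin{equation}\label{distortion}
  |\sin(A\theta-A\theta')|=\frac{|\sin(\theta-\theta')|}{|Ae_\theta|\,|Ae_{\theta'}|}.
\end{equation}
Put $T_u\mu=\sum p_i(A_i)_*\mu$ and $\ell_u(\theta)=\sum p_i\log|A_ie_\theta|$. The Lyapunov exponent is denoted by $L(u)=L_v(E)$.

If $u_i\ne u_j$, then $A_iA_j^{-1}$ and $A_i^{-1}A_j$ are unipotent with different fixed directions. The generated group is then unbounded and strongly irreducible, and the following theorem applies.

\begin{theorem}[{\rm Furstenberg, Le Page; see \cite{BL}}]\label{the:lepage}
Let $u\notin\R\one$. There is a unique probability measure $\nu_u$ with $T_u\nu_u=\nu_u$, and $L(u)=\int\ell_u\,\dd\nu_u$. Moreover, there are $n\ge1$ and $0<b\le1$ such that
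\[
  \sup_{\theta\ne\theta'}\ \sum_{|w|=n}p_w
  \biggl|\frac{\sin(A_w\theta-A_w\theta')}{\sin(\theta-\theta')}\biggr|^b<1 .
\]
\end{theorem}

By \eqref{distortion}, the last inequality persists in a neighbourhood of $u$. Iterating it, we find that for $u$ in a compact subset of $\R^N\setminus\R\one$ and any probability measure $\mu$,
\begin{equation}\label{weakconv}
  |\widehat{T_u^n\mu}(\xi)-\widehat{\nu_u}(\xi)|\le C|\xi|e^{-cn},\qquad \xi\in2\Z,
\end{equation}
with uniform $C,c>0$. In particular $\widehat{\nu_u}(\xi)$ is continuous in $u$.

\subsection{The Thouless formula}\label{ssec:thouless}

The function $\ids_v$ is continuous, and $L_v(E)=\int\log|E-E'|\,\dd\ids_v(E')$, see \cite{PF}. Thus $L_v-i\pi\ids_v$ is the boundary value of the holomorphic function $\int\log(E'-z)\,\dd\ids_v(E')$ on the upper half plane. By the local form of Privalov's theorem on conjugate functions, if $L_v$ is $C^\alpha$ on an open interval and $\alpha\notin\Z$, then so is $\ids_v$. Both functions are analytic outside $[\min v_i-2,\max v_i+2]$. For $v=0$ they are also analytic on $(-2,2)$.

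\section{A Transversality Condition}\label{sec:trans}

Fix $u$. We define a Markov chain $\zeta_n=(\tau_n,\phi_n)$ in $\R^N\times\R^2$, where $\phi_n=(\psi_n,\psi_{n-1})$, by
\begin{equation}\label{chain}
  \psi_{n+1}=u_{\omega_n}\psi_n-\psi_{n-1},\qquad
  \tau_{n+1}=\tau_n+\psi_n^2\,\mathbf{e}_{\omega_n}.
\end{equation}
Here $\mathbf{e}_1,\ldots,\mathbf{e}_N$ is the standard basis of $\R^N$. So $\psi$ solves the eigenvalue equation, and $\tau$ records how its mass is divided among the $N$ kinds of sites. Note that $\psi_n$ is determined by $\zeta_0$ and $\omega_0,\ldots,\omega_{n-1}$. The chain commutes with the scalings $(\tau,\phi)\mapsto(c^2\tau,c\phi)$, and we measure its size by
\[
  |\zeta|=(|\tau|^2+|\phi|^4)^{1/2}.
\]
For $\sigma>0$ and a compact set $K\subset\R^N$, let
\[
  \Theta_n(K)=\sup_{u\in K}\ \sup_{|\zeta_0|=1}\EE|\zeta_n|^{-\sigma}.
\]
Taking $\phi_0=0$ shows that $\Theta_n(K)\ge1$.

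\begin{definition}
An open set $\Omega\subset\R^N\setminus\R\one$ satisfies condition \eqref{T} if
\begin{equation*}\tag{T$_\sigma$}\label{T}
  \lim_{n\to\infty}\Theta_n(K)^{1/n}=1\quad\text{for every compact }K\subset\Omega .
\end{equation*}
\end{definition}

The chain describes the action on covectors of the maps
\[
  F_w(u,\theta)=(u,A_w(u)\theta).
\]

\begin{lemma}\label{lem:cotangent}
If $\eta\ne0$ is a covector at a point of $K\times\T$, then
\[
  \sum_{|w|=n}p_w|F_w^*\eta|^{-\sigma}\le\Theta_n(K)|\eta|^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Changing the sign of $\eta$ if necessary, write $\eta=\tau_0\cdot\dd u-\xi\,\dd\theta'$ at $(u,\theta')$, with $\xi\ge0$. Put $(\psi_0,\psi_{-1})=\sqrt\xi\,(\sin\theta',\cos\theta')$. Then $|\eta|=|\zeta_0|$, and in the coordinate $x'=\cot\theta'$ we have
\[
  \eta=\tau_0\cdot\dd u+\psi_0^2\,\dd x',\qquad x'=\psi_{-1}/\psi_0 .
\]
The map $F_i$ is given by $x'=u_i-1/x$. With $\psi_1=u_i\psi_0-\psi_{-1}$, this gives
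\[
  F_i^*\eta=(\tau_0+\psi_0^2\mathbf{e}_i)\cdot\dd u+\psi_1^2\,\dd x,\qquad x=\psi_0/\psi_1 ,
\]
which is one step of \eqref{chain}. The cases with a vanishing denominator follow by continuity. By induction, $|F_w^*\eta|=|\zeta_n|$ for $w=\omega_0\cdots\omega_{n-1}$.
\end{proof}

If $A_w$ contracts strongly at $\theta$, then a unit covector normal to the graph of $u\mapsto A_w(u)\theta$ has a very short pull-back. Condition \eqref{T} therefore says that only few of these graphs can be nearly tangent to a given hyperplane at a given point.

\section{Smoothness of the Density of States}\label{sec:smooth}

Given an open set $\Omega$ and $v\in V$, let $I_v=\{\,E:E\one-v\in\Omega\,\}$.

\begin{theorem}\label{the:main}
Suppose that $\Omega$ satisfies \eqref{T} and let $\alpha>0$. Let $X$ be the set of $v\in V$ for which $\ids_v$ or $L_v$ is not $C^\alpha$ on $I_v$. Then
\[
  \dimH X\le N+\alpha-\sigma .
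\]
\end{theorem}

The proof is in Section~\ref{sec:proof}. Since $\dim V=N-1$, the theorem has the following consequence.

\begin{corollary}\label{cor:ae}
If\/ $\Omega$ satisfies \eqref{T} and $0<\alpha<\sigma-1$, then $\ids_v$ and $L_v$ are $C^\alpha$ on $I_v$ for almost every $v\in V$.
\end{corollary}

\begin{remark}
Only potentials are excluded. For $v\notin X$ there are no exceptional energies in $I_v$.
\end{remark}

\begin{remark}
The conditions in \cite{T2} and \cite{DD} make the negative moments decay, and they lead to quasi-compact transfer operators. Decay is impossible here, because the maps $F_w$ preserve $u$. We will only show that Sobolev norms grow subexponentially, and the decay will come from \eqref{weakconv}.
\end{remark}

\section{A Supermartingale Criterion}\label{sec:criterion}

We now give a sufficient condition for \eqref{T} that involves only boundedly many steps of the chain.

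\begin{theorem}\label{the:criterion}
Let $\Omega\subset\R^N\setminus\R\one$ be open. Suppose that for every $u\in\Omega$ there are an integer $n\ge1$, a number $C$ and a continuous function $G$ on $\{\phi\ne0\}$ such that
\begin{equation}\label{lyapunov}
  C^{-1}|\zeta|^{-\sigma}\le G(\zeta)\le C|\phi|^{-2\sigma}
  \quad\text{and}\quad \EE\,G(\zeta_n)\le G(\zeta_0)
\end{equation}
for all $\zeta$ and $\zeta_0$ in this set. If $n$ and $C$ are bounded on compact subsets of\/ $\Omega$, then $\Omega$ satisfies \eqref{T}.
\end{theorem}

\begin{proof}
Let $u$ lie in a compact set $K\subset\Omega$. By \eqref{chain}, there is a constant $C_1$, depending on $K$, such that for $0\le r\le n$ and all $j$,
\begin{equation}\label{onestep}
  \bigl||\zeta_{j+r}|-|\zeta_j|\bigr|\le C_1\min\{|\phi_j|^2,|\phi_{j+r}|^2\}.
\end{equation}
Let $|\zeta_0|=1$ and $m\ge1$. Let $J$ be the first $j\ge0$ with $|\phi_{jn}|^2\ge1/(2C_1m)$, or $J=\infty$ if there is none. If $J\ge m$, then $|\zeta_{mn}|\ge1/2$ by \eqref{onestep}. On the other event, the Markov property at time $Jn$ and \eqref{lyapunov} give
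\[
  \EE\bigl[|\zeta_{mn}|^{-\sigma};J<m\bigr]\le C\,\EE\bigl[G(\zeta_{Jn});J<m\bigr]\le C^2(2C_1m)^\sigma .
\]
By \eqref{onestep}, $|\zeta_{mn+r}|$ is comparable to $|\zeta_{mn}|$ for $0\le r\le n$. Hence $\Theta_m(K)=O(m^\sigma)$.
\end{proof}

\section{Three Examples}\label{sec:examples}

In the first two examples we use vectors $d_1,\ldots,d_N\in\R^{N-1}$ such that the random vector $d_{\omega_0}$ has mean zero and identity covariance. They are obtained by completing the constant function to an orthonormal basis of $L^2(p)$. The map $\tau\mapsto(\sum\tau_i,\sum\tau_id_i)$ is then a linear isomorphism of $\R^N$.

\subsection{Weak disorder inside the band}

\begin{theorem}\label{the:bulk}
Let $I$ be an open set with closure in $(-2,2)\setminus\{0\}$, and let $0<\varepsilon<1$. There is a $\delta=\delta(p,I,\varepsilon)>0$ such that for every $\alpha>0$,
\[
  \dimH\{\,v\in V:|v|<\delta,\ \ids_v\text{ or }L_v\text{ is not }C^\alpha\text{ on }I\,\}\le\alpha-1+\varepsilon .
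\]
In particular, if $\alpha<N-\varepsilon$, then $\ids_v$ and $L_v$ are $C^\alpha$ on $I$ for almost every $v\in V$ with $|v|<\delta$.
\end{theorem}

For $\alpha<1-\varepsilon$ the exceptional set is empty, and we recover the H\"older theorem of \cite{B1}.

We will show that \eqref{T} holds with $\sigma=N+1-\varepsilon$, by comparing the chain with a diffusion. Let $B$ and $B'$ be independent standard Brownian motions in $\R$ and $\R^{N-1}$, and put
\[
  Y_t=e^{B_t+t/2},\qquad S_t=\int_0^tY_r\,\dd r,\qquad X_t=\int_0^tY_r\,\dd B'_r .
\]
Then $\EE Y_t^{-1}=1$ and $\EE Y_t^{-1/2}=e^{-t/8}$. For $Z_0=(y,a,x)\in[0,\infty)\times\R\times\R^{N-1}$, let
\begin{equation}\label{diffusion}
  Z_t=(yY_t,\ a+yS_t,\ x+yX_t).
\end{equation}

\begin{lemma}\label{lem:diffusion}
Let $1\le\sigma<N+1$. There are $0<\beta<1/2$ and an integer $t\ge1$ such that
\[
  \EE\bigl[Y_t^{-\beta}|Z_t|^{\beta-\sigma}\bigr]\le\tfrac12\quad\text{whenever }|Z_0|=1 .
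\]
\end{lemma}

\begin{proof}
Take $\beta$ so small that $\sigma_0=(\sigma-\beta)/(1-2\beta)<N+1$, and fix $\sigma_0<\sigma_1<\sigma_2<N+1$. We first show that
\begin{equation}\label{smallball}
  \PP\bigl(Y_t\le r,\ |a+S_t|\le r,\ |x+X_t|\le r\bigr)\le Cr^{\sigma_2}
\end{equation}
for all $t\ge1$, $r>0$, $a$ and $x$. We may assume that $r<1$. Let $\eta=(N+1-\sigma_2)/N$, and let $\mathcal{A}$ be the event that $|B|\le\eta\log(1/r)$ on $[0,1]$. Its complement has probability $O(r^{N+1})$ by the Gaussian tail bound. On $\mathcal{A}$ we have $Y\ge r^\eta$ on $[0,1]$.

Given $B$, the vector $X_t$ is Gaussian, with covariance $\int_0^tY^2$ times the identity. On $\mathcal{A}$ the third inequality in \eqref{smallball} therefore has conditional probability at most $Cr^{(1-\eta)(N-1)}$.

Next write $B=\bar B+\Gamma h$, where $h(t')=\max\{0,\min\{t',1-t'\}\}$ and $\Gamma=2B_{1/2}-B_1$. Then $\Gamma$ is standard normal and independent of $\bar B$, and $Y_t$ depends only on $\bar B$. Given $\bar B$, the values of $\Gamma$ for which $\mathcal{A}$ occurs form an interval. On this interval $\partial S_t/\partial\Gamma=\int_0^1hY\ge r^\eta/4$. So the conditional probability that both $\mathcal{A}$ and the second inequality hold is at most $Cr^{1-\eta}$. Finally, $\PP(Y_t\le r)\le r\,\EE Y_t^{-1}=r$. The product of the three bounds is $Cr^{N+1-N\eta}$, which proves \eqref{smallball}.

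Now let $|Z_0|=1$, let $t$ be an integer and let $r\le1/2$. We claim that
\begin{equation}\label{polyt}
  \PP(|Z_t|\le r)\le Ct^{\sigma_1+1}r^{\sigma_1}.
\end{equation}
This is trivial if $y=0$. Otherwise put $y_j=yY_j$ and write $Z_{j+1}-Z_j=y_j\Delta_j$. The vector $\Delta_j$ is independent of the past at time $j$ and has the law of $(Y_1-1,S_1,X_1)$, so all its moments are finite. If $|Z_t|\le r$, then $2ty_j|\Delta_j|\ge1$ for some integer $0\le j<t$. Hence
\[
  \PP(|Z_t|\le r)\le\sum_{j<t}\EE\bigl[(2ty_j|\Delta_j|)^{\sigma_1};\ |Z_t|\le r\bigr].
\]
Condition on the past at time $j$. By \eqref{smallball} and the Markov property, the event $|Z_t|\le r$ has conditional probability at most $C(r/y_j)^{\sigma_2}$. H\"older's inequality with exponent $\sigma_2/\sigma_1$ bounds the conditional expectation by $C(ty_j)^{\sigma_1}(r/y_j)^{\sigma_1}$. This proves \eqref{polyt}.

It follows that $\EE|Z_t|^{-\sigma_0}\le Ct^{\sigma_1+1}$. By H\"older's inequality,
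\[
  \EE\bigl[Y_t^{-\beta}|Z_t|^{\beta-\sigma}\bigr]
  \le\bigl(\EE Y_t^{-1/2}\bigr)^{2\beta}\bigl(\EE|Z_t|^{-\sigma_0}\bigr)^{1-2\beta}
  \le Ce^{-\beta t/4}t^{\sigma_1+1},
\]
which is at most $1/2$ for large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:bulk}]
Let $\sigma=N+1-\varepsilon$, and take $\beta$ and $t$ from Lemma~\ref{lem:diffusion}. We verify \eqref{lyapunov} on
\[
  \Omega=\{\,E\one-v:E\in I,\ v\in V,\ 0<|v|<\delta\,\}
\]
for small $\delta$. We use the Pr\"ufer variables of \cite{PF}; a diffusion limit for them is studied in \cite{KVV}.

Write $E=2\cos k$ with $0<k<\pi$, and $u_i=E+\gamma b_i\sin k$, where $\gamma>0$, $\sum p_ib_i=0$ and $\sum p_ib_i^2=1$. The $b_i$ are bounded in terms of $p$, and $\gamma=O(\delta)$. Put
\[
  z_j=e^{ik}\psi_j-\psi_{j-1}=\sqrt{y_j}\,e^{i\vartheta_j}.
\]
Then $\psi_j\sin k=\sqrt{y_j}\sin\vartheta_j$ and $z_{j+1}=e^{ik}\sqrt{y_j}\,(e^{i\vartheta_j}+\gamma b_{\omega_j}\sin\vartheta_j)$. Hence $\vartheta_{j+1}=\vartheta_j+k+O(\gamma)$ and
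\begin{equation}\label{logy}
  \log\frac{y_{j+1}}{y_j}=\gamma b_{\omega_j}\sin2\vartheta_j
  +\gamma^2b_{\omega_j}^2\bigl(\sin^2\vartheta_j-\tfrac12\sin^22\vartheta_j\bigr)+O(\gamma^3).
\end{equation}
For $\tau$ we use the coordinates
\[
  a=\gamma^2\sin^2k\sum\tau_i,\qquad x=\tfrac{2}{\sqrt3}\,\gamma\sin^2k\sum\tau_id_i .
\]
In step $j$ they increase by $y_j\gamma^2\sin^2\vartheta_j$ and $y_j\frac{2}{\sqrt3}\gamma d_{\omega_j}\sin^2\vartheta_j$. So after $n=\lfloor2t/\gamma^2\rfloor$ steps, the vector $Z=(y,a,x)$ has been changed as in \eqref{diffusion}, with a random triple $(Y^\gamma,S^\gamma,X^\gamma)$ in place of $(Y_t,S_t,X_t)$. Denote the new vector by $Z^\gamma$.

We claim that this triple converges in law to $(Y_t,S_t,X_t)$ along any sequence with $\gamma\to0$, however $E\in I$, $b$ and $\vartheta_0$ vary along it. For $m=2,4$ and $l\le n$, telescoping gives
\[
  (e^{imk}-1)\sum_{j<l}e^{im\vartheta_j}=O(1+n\gamma).
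\]
By the assumption on $I$, the factor $e^{imk}-1$ is bounded away from zero. So $\gamma^2\sum_{j<l}e^{im\vartheta_j}=O(\gamma)$. In sums with weight $\gamma^2$ we may thus replace
\[
  \sin^2\vartheta_j,\quad\sin^22\vartheta_j,\quad\sin^4\vartheta_j,\quad\sin^2\vartheta_j\sin2\vartheta_j
\]
by their means $\frac12$, $\frac12$, $\frac38$, $0$, with a total error $O(\gamma)$. Let each step take time $\gamma^2/2$. The martingale
\[
  \sum_{j<l}\Bigl(\gamma b_{\omega_j}\sin2\vartheta_j,\ \tfrac{2}{\sqrt3}\gamma d_{\omega_j}\sin^2\vartheta_j\Bigr)
\]
has jumps $O(\gamma)$, and its predictable covariation at time $t'\le t$ is $t'\,\mathrm{Id}+O(\gamma)$. It converges to $(B,B')$ by the martingale invariance principle \cite[Theorem~7.1.4]{EK}. Replacing $b_{\omega_j}^2$ by $1$ in \eqref{logy} changes the sums by a martingale of size $O(\gamma)$ in $L^2$. Hence $y_l/y_0$ converges, jointly with the martingale, to the process $Y$. The increasing process $\gamma^2\sum_{j<l}\sin^2\vartheta_j$ converges to the time. The claim now follows from the convergence theorem for stochastic integrals \cite[Theorem~2.2]{KP}.

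By \eqref{logy}, $\EE(y_j/y_0)^q\le(1+C_q\gamma^2)^j$ for every real $q$. Together with the inequalities of Minkowski and Burkholder, this shows that each moment of $1/Y^\gamma$, $S^\gamma$ and $X^\gamma$ stays bounded as $\gamma\to0$. Moreover, if $|Z|=1$, then
\[
  |Z^\gamma|^{-1}\le1+(1+|S^\gamma|+|X^\gamma|)/Y^\gamma .
\]
So the variables $(Y^\gamma)^{-\beta}|Z^\gamma|^{\beta-\sigma}$ are uniformly integrable. The set $\{|Z|=1,\ y\ge0\}$ is compact. Lemma~\ref{lem:diffusion} and the claim therefore show that for small $\delta$,
\[
  \EE\bigl[(Y^\gamma)^{-\beta}|Z^\gamma|^{\beta-\sigma}\bigr]\le1
\]
for all $u\in\Omega$, all $\vartheta_0$ and all $Z$ with $|Z|=1$.

By homogeneity, $G=y^{-\beta}|Z|^{\beta-\sigma}$ satisfies $\EE\,G(\zeta_n)\le G(\zeta_0)$. Also $|Z|^{-\sigma}\le G\le y^{-\sigma}$. On a compact subset of $\Omega$, the number $\gamma$ is bounded below, so $n$ is bounded, $|Z|$ is comparable to $|\zeta|$, and $y$ is comparable to $|\phi|^2$. Theorems~\ref{the:criterion} and~\ref{the:main} finish the proof.
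\end{proof}

\subsection{Weak disorder at all energies}

The averaging above fails near $E=0$ and $E=\pm2$. At the cost of four derivatives it can be avoided.

\begin{theorem}\label{the:line}
Let $0<\alpha<N-4$. There is a $\delta=\delta(p,\alpha)>0$ such that $\ids_v$ and $L_v$ are $C^\alpha$ on $\R$ for almost every $v\in V$ with $|v|<\delta$.
\end{theorem}

\begin{proof}
Fix $\sigma$ with $\alpha+1<\sigma<N-3$. By Corollary~\ref{cor:ae} and Section~\ref{ssec:thouless}, it suffices to verify \eqref{lyapunov} on
\[
  \Omega=\{\,E\one-v:|E|<2+2\delta,\ v\in V,\ 0<|v|<\delta\,\}.
\]
For $u\in\Omega$, all the $u_i$ are within $3\delta$ of some $E_0\in[-2,2]$. Let $\psi^0$ be the solution of $\psi^0_{j+1}=E_0\psi^0_j-\psi^0_{j-1}$ with initial vector $\phi$, and put $Q(\phi)=\sum_{j=0}^{n-1}(\psi^0_j)^4$. For fixed $n\ge2$, this is comparable to $|\phi|^4$. There is an absolute constant $C_0$ such that for large $n$,
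\begin{equation}\label{flat}
  \max_{|j|\le n}(\psi^0_j)^4\le C_0Q(\phi)/n .
\end{equation}
Indeed, after multiplying by $(-1)^j$ we may assume that $E_0=2\cos k$ with $0\le k\le\pi/2$. If $kn\ge4$, write $\psi^0_j=A\cos(kj+k_0)$ and note that $\sum_{j<n}(\psi^0_j)^2\ge\frac12A^2(n-1/\sin k)\ge nA^2/4$. If $kn\le4$, then $\psi^0_j=f(j/n)$, where $f''=-(kn)^2f$. On this compact family of two-dimensional spaces the norms of $C^1[-1,1]$ and $L^4[0,1]$ are uniformly equivalent, and $Q/n$ is a Riemann sum for $\int_0^1f^4$.

Applied to the solution shifted by $n$, \eqref{flat} shows that $n$ steps of the unperturbed equation decrease $Q$ by at most a factor $C_0$. Normalise so that $Q(\phi_0)=1$. Given $n$, we can then choose $\delta$ so small that for all $\omega$,
\[
  Q(\phi_n)\ge\frac1{2C_0},\qquad\max_{0\le j<n}\psi_j^4\le\frac{2C_0}n,\qquad
  \Bigl|\sum_{j=0}^{n-1}\psi_j^4-1\Bigr|\le\frac1n .
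\]
The vector $x=\sum\tau_id_i$ changes in $n$ steps by the martingale sum $\Delta=\sum_{j<n}\psi_j^2d_{\omega_j}$. This sum has mean zero and covariance $c\,\mathrm{Id}$, with $|c-1|\le1/n$. It has uniformly sub-Gaussian tails by Azuma's inequality. By the martingale central limit theorem, it converges in law to a standard normal vector $\Gamma$ as $n\to\infty$, uniformly in $u$ and $\phi_0$.

Put $\kappa=(N-3-\sigma)/2$, $\kappa'=\kappa/(2C_0)$ and $G=(|x|^2+\kappa Q(\phi))^{-\sigma/2}$. The bounds on $G$ in \eqref{lyapunov} are clear. It remains to show that for large $n$ and all $x\in\R^{N-1}$,
\begin{equation}\label{superharmonic}
  \EE(|x+\Delta|^2+\kappa')^{-\sigma/2}\le(|x|^2+\kappa)^{-\sigma/2}.
\end{equation}
The Laplacian of $|x|^{-\sigma}$ is $-2\sigma\kappa|x|^{-\sigma-2}$. Use Taylor's formula where $|\Delta|\le|x|/2$ and the tail bound elsewhere. For large $|x|$, this bounds the left side of \eqref{superharmonic} by
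\[
  |x|^{-\sigma}\bigl(1-c\sigma\kappa|x|^{-2}+O(|x|^{-3})\bigr).
\]
The right side is at least $|x|^{-\sigma}(1-\frac12\sigma\kappa|x|^{-2})$. So \eqref{superharmonic} holds outside a ball whose radius does not depend on $n$.

The function $h(x,t)=(|x|^2+\kappa'+\kappa t)^{-\sigma/2}$ satisfies $\frac12\nabla_x^2h\le\partial_th$. Therefore
\[
  \EE\,h(x+\Gamma,0)\le h(x,1)<(|x|^2+\kappa)^{-\sigma/2}.
\]
Since $h(\cdot,0)$ is bounded and Lipschitz, \eqref{superharmonic} also holds on the ball when $n$ is large.
\end{proof}

\subsection{Disorder of any strength}

\begin{theorem}\label{the:strong}
Let $R,\alpha>0$ and suppose that
\[
  \max_ip_i\le(2R+3)^{-12(\alpha+7)} .
\]
Then $\ids_v$ and $L_v$ are $C^\alpha$ on $\R$ for all $v\in V\cap(-R,R)^N$ outside a set of dimension at most $N-2$.
\end{theorem}

For equally likely values, the order of smoothness thus grows at least in proportion to $\log N/\log(2R+3)$. This ratio of entropy to growth rate is of the same form as Halperin's bound.

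\begin{proof}
Let $\sigma=\alpha+2$, $p_*=\max p_i$ and $D=(2R+3)^2$. Let $\Omega$ be given by $|E|<R+2$ and $0\ne v\in V\cap(-R,R)^N$. It suffices to verify \eqref{lyapunov} on $\Omega$ with $n=2$. On $\Omega$ we have $\norm{A_i^{\pm1}}^2\le D$. Put
\[
  x=\sum\tau_i(\mathbf{e}_i-p),\qquad\eta=\frac{|\phi|^2}{4D},\qquad
  \varrho^2=|x|^2+\eta^2,\qquad G=\varrho^{-\sigma}.
\]
The bounds on $G$ are clear. Normalise so that $\varrho=1$ at time $0$, and let $\varrho_2$ be its value at time $2$. In two steps $x$ changes by
\[
  \Delta=\psi_0^2(\mathbf{e}_{\omega_0}-p)+\psi_1^2(\mathbf{e}_{\omega_1}-p).
\]
We have $4\eta\le\psi_0^2+\psi_1^2\le4D^2\eta$ and $|p|\le\sqrt{p_*}\le1/5$. Since $2^{-1/2}-1/5>1/2$, it follows that $2\eta\le|\Delta|\le8D^2\eta$. The two terms of $\Delta$ are martingale differences, so
\[
  \EE\langle x,\Delta\rangle=0,\qquad\EE\langle x,\Delta\rangle^2\le16D^4p_*\eta^2 .
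\]
We have two lower bounds for $\varrho_2$. The first is
\[
  \varrho_2^2\ge|x+\Delta|^2\ge1+3\eta^2+2\langle x,\Delta\rangle .
\]
The second is $\varrho_2\ge m:=1/(32D^4)$. Indeed, if $\eta\le1/(32D^2)$, then $\varrho_2\ge|x|-|\Delta|\ge1/2$, and otherwise $\varrho_2\ge\eta/D^2\ge m$.

Let $f(t)=t^{-\sigma/2}$ for $t\ge m^2$, and continue $f$ to the left by its tangent line. Then $f$ is decreasing and $0\le f''\le2^\sigma m^{-\sigma-4}$. As $\sigma\ge2$ and $\eta\le1$, we have $f(1+3\eta^2)\le1-\frac34\eta^2$. Taylor's formula gives
\[
  \EE\,G(\zeta_2)\le\EE f\bigl(1+3\eta^2+2\langle x,\Delta\rangle\bigr)
  \le1-\tfrac34\eta^2+2^\sigma m^{-\sigma-5}p_*\eta^2 .
\]
Since $D\ge9$, the assumption implies that $p_*\le D^{-6(\sigma+5)}\le(m/2)^{\sigma+5}$. So the right side is at most $1=G(\zeta_0)$.
\end{proof}

\section{Proof of Theorem \ref{the:main}}\label{sec:proof}

Put $s=\sigma/2$. Since $\Omega$ is a countable union of small balls, it is enough to treat an open ball $O$ whose closure lies in the interior of a closed ball $K\subset\Omega$. Choose smooth functions $\chi_0,\chi\colon\R^N\to[0,1]$, supported in $K$, such that $\chi_0=1$ on $O$ and $\chi=1$ on the support of $\chi_0$. Write $\Theta_n=\Theta_n(K)$.

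We first show that $\nu_u$ has almost $s$ derivatives jointly in $u$ and $\theta$, in a suitable Sobolev sense. We then show that $L$ has about twice as many.

\subsection{An invariant norm}

Regard a neighbourhood of $K$ as a subset of a large flat torus $\Pi$. Modify the entries $u_i$ of the matrices outside this neighbourhood so that they become smooth on $\Pi$. The $F_w$ are then diffeomorphisms of the torus $M=\Pi\times\T$. Let $U_w$ be the push-forward of densities by $F_w$, and $T=\sum p_iU_i$. On each circle $\{u\}\times\T$ with $u\in K$, the operator $T$ acts as $T_u$.

Denote frequencies on $M$ by $(\tau,\xi)$, where $\xi\in2\Z$, and define Fourier multipliers
\[
  \Lambda=(1+|\tau|^2+\xi^2)^{1/2},\qquad W=\max\{1,|\xi|\}^{-1/2}.
\]
Let $\KK=H^{-1/2}(\T)$, with the norm $\norm f_\KK=\norm{Wf}_{L^2(\T)}$. For $f$ on $M$ put
\[
  \norm f_r=\norm{W\Lambda^rf}_{L^2(M)},\qquad\norm f_{H^r}=\norm{\Lambda^rf}_{L^2(M)}.
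\]

Since $-\log|\sin\theta|=\log2+\sum_{k\ge1}k^{-1}\cos2k\theta$, a smooth function $f$ on $\T$ with mean zero satisfies
\[
  \norm f_\KK^2=-c\iint\log|\sin(\theta-\theta')|\,f(\theta)\overline{f(\theta')}\,\dd\theta\,\dd\theta'
\]
with an absolute constant $c>0$. By \eqref{distortion} and the vanishing of the mean, this energy is unchanged when $f$ is pushed forward by an element of $\mathrm{SL}_2(\R)$. Let $\mathcal{D}$ be the space of smooth functions on $M$ with mean zero on every circle $\{u\}\times\T$. It is preserved by $U_w$ and $\Lambda^s$, and
\begin{equation}\label{isometry}
  \norm{U_wf}_0=\norm f_0,\qquad\norm{Tf}_0\le\norm f_0,\qquad f\in\mathcal{D}.
\end{equation}

We use the standard calculus of pseudodifferential operators on $M$, see \cite{Tay}. By the change of variables formula,
\[
  P_w=U_w\Lambda^sU_w^{-1}
\]
is a classical operator of order $s$ with principal symbol $|F_w^*\eta|^s$, and its inverse $U_w\Lambda^{-s}U_w^{-1}$ has order $-s$. The multiplier $W$ does not belong to this calculus, so we need a lemma.

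\begin{lemma}\label{lem:commutator}
The operator $WP_wW^{-1}-P_w$ is bounded from $H^{s-1}$ to $L^2$.
\end{lemma}

\begin{proof}
Since $F_w$ preserves $u$, the symbol $|F_w^*\eta|^s-|\eta|^s$ vanishes where $\xi=0$. It is therefore $\xi$ times a symbol that is smooth and homogeneous of degree $s-1$ for $\eta\ne0$. Hence
\[
  P_w=\Lambda^s+RD_\theta+R',\qquad D_\theta=-i\partial_\theta,
\]
where $R$ and $R'$ have order $s-1$. As $W$ commutes with $\Lambda$ and $D_\theta$, it suffices to show that $(WRW^{-1}-R)(1+|D_\theta|)$ is bounded from $H^{s-1}$ to $L^2$ for every $R$ of order $s-1$.

Write $R=\sum_{k\in2\Z}R_k$, where
\[
  R_k=\frac1\pi\int_0^\pi e^{-ikt}\,e^{itD_\theta}Re^{-itD_\theta}\,\dd t
\]
moves the frequency $\xi$ to $\xi+k$. All iterated commutators of $R$ with $D_\theta$ have order $s-1$. So the norms of $R_k\colon H^{s-1}\to L^2$ decay faster than any power of $k$. Now $(WR_kW^{-1}-R_k)(1+|D_\theta|)$ is $R_k$ composed with the multiplier
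\[
  \Bigl(\frac{W(\xi+k)}{W(\xi)}-1\Bigr)(1+|\xi|).
\]
This is $O(|k|)$ if $|k|\le|\xi|/2$, by the mean value theorem, and $O(|k|^{3/2})$ otherwise. Summing over $k$ proves the lemma.
\end{proof}

\subsection{Regularity of the stationary measures}

The next estimate adapts the arguments of \cite{T2} and \cite{DD} to our norm. This is where transversality enters.

\begin{lemma}\label{lem:LY}
For every $n$ there is a constant $C_n$ such that
\[
  \norm{T^nf}_s\le4\sqrt{\Theta_n}\,\norm f_s+C_n\norm f_0
\]
for all $f\in\mathcal{D}$ with $\chi f=f$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $n$. For $|w|=n$ put $g_w=WU_wf$. Then $\chi g_w=g_w$, because $W$ and $U_w$ act on each circle separately. By \eqref{isometry},
\[
  \norm{g_w}_{L^2}=\norm f_0,\qquad
  \norm{WP_wW^{-1}g_w}_{L^2}=\norm{U_w\Lambda^sf}_0=\norm f_s .
\]
Lemma~\ref{lem:commutator} gives $\norm{P_wg_w}_{L^2}\le\norm f_s+C\norm{g_w}_{H^{s-1}}$. For any $\varepsilon>0$,
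\[
  \norm{g_w}_{H^{s-1}}\le\varepsilon\norm{g_w}_{H^s}+C_\varepsilon\norm{g_w}_{L^2}
  \le C\varepsilon\norm{P_wg_w}_{L^2}+C_\varepsilon\norm f_0 .
\]
Taking $\varepsilon$ small, we get
\[
  \norm{P_wg_w}_{L^2}\le a:=2\norm f_s+C\norm f_0 .
\]

Let $S_w=\Lambda^s\chi P_w^{-1}$. The operator $\sum p_wS_wS_w^*$ has order zero, and by Lemma~\ref{lem:cotangent} its principal symbol satisfies
\[
  \chi^2\sum_{|w|=n}p_w\frac{|\eta|^\sigma}{|F_w^*\eta|^\sigma}\le\Theta_n .
\]
By G\aa rding's inequality, every smooth $h$ satisfies
\[
  \sum p_w\norm{S_w^*h}_{L^2}^2\le2\Theta_n\norm h_{L^2}^2+C'\norm h_{H^{-s}}^2 .
\]
Take $h=\Lambda^sWT^nf=\sum p_wS_wP_wg_w$. Then $\norm h_{L^2}=\norm{T^nf}_s$, and $\norm h_{H^{-s}}\le\norm f_0$ by \eqref{isometry}. The Cauchy--Schwarz inequality gives
\[
  \norm h_{L^2}^2=\sum p_w\langle P_wg_w,S_w^*h\rangle
  \le a\bigl(2\Theta_n\norm h_{L^2}^2+C'\norm f_0^2\bigr)^{1/2}.
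\]
Since $\Theta_n\ge1$, either $\norm h_{L^2}^2\le C'\norm f_0^2$ or $\norm h_{L^2}\le a\sqrt{3\Theta_n}$. The lemma follows in both cases.
\end{proof}

Let $\rho$ be the normalised Lebesgue measure on $\T$, identified with its density, and define a distribution on $M$ by
\[
  g(u)=\chi_0(u)(\nu_u-\rho).
\]

\begin{lemma}\label{lem:sobolev}
We have $\norm g_r<\infty$ for every $0<r<s$.
\end{lemma}

\begin{proof}
Let $f=\chi_0(T\rho-\rho)\in\mathcal{D}$. Lemma~\ref{lem:LY} applies to all $T^jf$. Iterating it and using \eqref{isometry}, we get
\[
  \limsup_{j\to\infty}\norm{T^jf}_s^{1/j}\le\bigl(4\sqrt{\Theta_n}\bigr)^{1/n}
\]
for every $n$. By \eqref{T}, the left side is at most $1$.

On the other hand, $T^jf=\chi_0(T^{j+1}\rho-T^j\rho)$, so \eqref{weakconv} gives $\norm{T^jf}_{-2}\le Ce^{-cj}$. The logarithm of $\norm{T^jf}_r$ is convex in $r$. Hence $\norm{T^jf}_r$ decays exponentially for $0<r<s$. Finally, $\sum_{j\ge0}T^jf=g$ by \eqref{weakconv}.
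\end{proof}

\subsection{A quadratic formula for the Lyapunov exponent}

The formula $L(u)=\int\ell_u\,\dd\nu_u$ is linear in $\nu_u$. We replace it by one in which an approximation of $\nu_u$ causes only a quadratic error. The principle is that of the Rayleigh quotient and of Wigner's $2n+1$ rule in perturbation theory.

The form $b(x,y)=x_1y_1-x_2y_2$ on $\R^2$ satisfies $b(A_ix,y)=b(x,A_iy)$. Hence
\[
  \FF_u(f,f')=\sum_ip_i\iint\log\frac{|b(A_ie_\theta,e_{\theta'})|}{|b(e_\theta,e_{\theta'})|}\,
  f(\theta)f'(\theta')\,\dd\theta\,\dd\theta'
\]
is a symmetric bilinear form on smooth functions on $\T$.

\begin{lemma}\label{lem:quadratic}
There is a constant $C$ with the following property. If $u\in O$, $\nu_u\in\KK$, and $\mu$ is a smooth function on $\T$ with integral $1$, then
\[
  |L(u)-\FF_u(\mu,\mu)|\le C\norm{\mu-\nu_u}_\KK^2 .
\]
\end{lemma}

\begin{proof}
We have $b(e_\theta,e_{\theta'})=\cos(\theta+\theta')$. Let
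\[
  \mathcal{B}(f,f')=\iint\log|\cos(\theta+\theta')|\,f(\theta)f'(\theta')\,\dd\theta\,\dd\theta' .
\]
The Fourier coefficients of $\log|\cos\theta|$ are $O(1/(1+|\xi|))$, so $\mathcal{B}$ is bounded on $\KK\times\KK$. Since $A_ie_\theta=\pm|A_ie_\theta|\,e_{A_i\theta}$,
\begin{equation}\label{form}
  \FF_u(f,f')=\mathcal{B}(T_uf-f,f')+\int\ell_uf\cdot\int f' .
\end{equation}
The operator $T_u$ is a contraction on the elements of $\KK$ with mean zero, and $T_u\rho$ is smooth. So $T_u$ is bounded on $\KK$, uniformly for $u\in O$. Therefore $\FF_u$ extends to a symmetric form on $\KK$, with a uniform bound, and \eqref{form} remains true. Taking $f=\nu_u$ gives $\FF_u(\nu_u,\mu)=\FF_u(\nu_u,\nu_u)=L(u)$. By symmetry,
\[
  \FF_u(\mu-\nu_u,\mu-\nu_u)=\FF_u(\mu,\mu)-L(u). \qedhere
\]
\end{proof}

\subsection{The exceptional set}

We conclude with a Littlewood--Paley decomposition, in the spirit of \cite{PS}. Fix $0<r<s$ and $\beta>\alpha$. Let $\Phi_j$ be the multiplier $\varphi(2^{-j}\tau)\varphi_1(2^{-j}\xi)$, where $\varphi$ and $\varphi_1$ are real, even, smooth, compactly supported, and equal to $1$ near the origin. Put $g_j=(\Phi_{j+1}-\Phi_j)g$.

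The frequencies of $g_j$ have size comparable to $2^j$. By Lemma~\ref{lem:sobolev}, $\norm{\partial_u^\gamma g_j}_0\le C_\gamma2^{j(|\gamma|-r)}$ for every multi-index $\gamma$. Apply Sobolev's inequality for $\KK$-valued functions on each dyadic cube $Q$ of side $2^{-j}$ that meets $O$. For large $j$ this gives
\[
  \sum_Q\sup_{u\in Q}\norm{g_j(u)}_\KK^2
  \le C\sum_{|\gamma|\le N}2^{j(N-2|\gamma|)}\norm{\partial_u^\gamma g_j}_0^2
  \le C2^{j(N-2r)} .
\]
Call $Q$ bad if its term in this sum exceeds $2^{-\beta j}$. There are at most $C2^{j(N+\beta-2r)}$ bad cubes of side $2^{-j}$.

Let $X'$ be the set of $v\in V$ for which the line $\R\one-v$ meets bad cubes of infinitely many sizes. The $v$ whose lines meet a given cube of side $2^{-j}$ form a set of diameter $O(2^{-j})$. Hence
\begin{equation}\label{dimension}
  \dimH X'\le N+\beta-2r .
\end{equation}
If the right side is negative, there are no bad cubes for large $j$, and $X'$ is empty.

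Fix $v\notin X'$ such that the interval $J=\{\,E:E\one-v\in O\,\}$ is not empty. We show that $L_v$ and $\ids_v$ are $C^\alpha$ on $J$. Put $\mu_j(u)=\rho+(\Phi_jg)(u)$. This is a smooth function on $\T$ with integral $1$. Each Fourier coefficient of $g(u)$ is continuous in $u$, and the multipliers $\varphi(2^{-j}\tau)$ form an approximate identity on $\Pi$. So the Fourier coefficients of $\mu_j(u)$ converge to those of $\nu_u$ at every $u\in O$.

For large $j$ and $u\in J\one-v$ we have $\norm{g_j(u)}_\KK\le2^{-\beta j/2}$. Summing, we find that $\nu_u\in\KK$ and $\norm{\mu_j(u)-\nu_u}_\KK\le C2^{-\beta j/2}$. Let
\[
  L^{(j)}(E)=\FF_u(\mu_j(u),\mu_j(u)),\qquad u=E\one-v .
\]
By Lemma~\ref{lem:quadratic},
\begin{equation}\label{approx}
  \sup_J|L_v-L^{(j)}|\le C2^{-\beta j}.
\end{equation}

The Fourier coefficients of $g(u)$ are bounded uniformly in $u$, and only $O(2^j)$ of them occur in $\mu_j$. Hence $\norm{\mu_j}_{C^m(M)}\le C_m2^{(m+1)j}$ for every $m$, and the same holds for $T\mu_j$. The kernel of $\mathcal{B}$ is integrable and does not depend on $u$. So \eqref{form} gives
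\begin{equation}\label{derivatives}
  \norm{L^{(j)}}_{C^m(J)}\le C_m2^{(m+2)j}.
\end{equation}
Choose $\alpha'\notin\Z$ with $\alpha<\alpha'<\beta$. By \eqref{approx}, \eqref{derivatives} and the interpolation inequality for H\"older norms,
\[
  \norm{L^{(j+1)}-L^{(j)}}_{C^{\alpha'}(J)}
  \le C_m\,2^{-\beta j(1-\alpha'/m)}\,2^{(m+2)j\alpha'/m}.
\]
As $m\to\infty$, the coefficient of $j$ in the exponent tends to $\alpha'-\beta<0$. For large $m$ the right side is therefore summable in $j$, and $L_v$ is $C^{\alpha'}$ on $J$. By Section~\ref{ssec:thouless}, so is $\ids_v$.

We have shown that the $v$ for which $L_v$ or $\ids_v$ fails to be $C^\alpha$ on $\{\,E:E\one-v\in O\,\}$ all lie in $X'$. Letting $\beta\to\alpha$ and $r\to\sigma/2$ in \eqref{dimension} completes the proof. \qed

\end{document}
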